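\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[final]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\bv}{\bar v}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Total curvature of shortest paths]{On the total curvature of shortest paths on convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

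\begin{document}

\begin{abstract}
We prove that the total curvature of a shortest path on a convex hypersurface of $\R^d$ is bounded by a constant depending only on $d$, and that the best such constant grows at least exponentially with $d$.
\end{abstract}

\maketitle

In their work on approximate shortest paths on polytopes, Agarwal, Har-Peled, Sharir and Varadarajan \cite{AHSV} conjectured that the total curvature of a shortest path on a convex surface in $\R^3$ is bounded by a universal constant (see also \cite{Pach}). Bounds depending on the shape of the surface were obtained by Liberman \cite{Lib} and by B\'ar\'any, Kuperberg and Zamfirescu \cite{BKZ}, in terms of the ratio between diameter and inradius, and by Usov \cite{Usov} for graphs of Lipschitz convex functions. The conjecture itself was proved by Lebedeva and Petrunin \cite{LP}. To our knowledge, the same question for convex hypersurfaces of $\R^d$ has remained open for every $d\geq 4$.

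Here we answer it in all dimensions, and we show that no bound can be independent of the dimension. Definitions are collected in Section~\ref{s:prelim}.

\begin{theorem}\label{t:main}
Let $d\geq3$, and let $\cT_d$ be the supremum of the total curvature $\tc(\gamma)$ over all convex bodies $K\subset\R^d$ and all shortest paths $\gamma$ in $\de K$. Then
\begin{equation}\label{e:main}
2^{\frac d4-2}\leq \cT_d\leq \exp\big((Cd)^d\big),
\end{equation}
where $C$ is an absolute constant. Moreover, if $K$ is compact and smooth and $\gamma\colon[0,L]\to\de K$ has unit speed, then
\begin{equation}\label{e:linear}
\tc(\gamma)\leq \exp\big((Cd)^d\big)\,\diam\gamma'([0,L]).
\end{equation}
\end{theorem}

In particular a shortest path on a convex polytope has at most $\cT_d/\alpha$ corners of exterior angle $\alpha$ or more, whatever the shape of the polytope and the number of its facets.

The argument of \cite{LP} applies the Gauss--Bonnet formula to regions cut out by the path, and is specific to surfaces. We do not use it, so for $d=3$ we obtain a new proof. Minimality enters only through a comparison with paths made of two segments. Some global comparison is unavoidable, as the first example shows.

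\begin{example}
The helix $t\mapsto 2^{-1/2}(\cos t,\sin t,t)$ is a geodesic on the boundary of a solid cylinder. Its arcs have no conjugate points, hence they minimize length among nearby curves. Their total curvature is unbounded.
\end{example}

One could hope to prove Theorem~\ref{t:main} by showing that a true shortest path goes around the body only a bounded number of times. This is false.

\begin{example}
For every $N$ there is a convex polytope in $\R^3$ carrying a shortest path which winds more than $N$ times around a line \cite{BKZ}. So the number of turns cannot be controlled. What we shall control is the number of consecutive turns of comparable size.
\end{example}

We do not know the true growth of $\cT_d$: the upper bound in \eqref{e:main} is more than doubly exponential, and we make no claim that it is sharp.

Our strategy comes from the note \cite{GS} of Ghiraldin and Spolaor, which in turn adapts a covering argument of \cite{NV}. There the points of top multiplicity of a multivalued harmonic function are counted by showing that none can lie in an annulus across which the frequency function drops little. We count instead the \emph{turns} of $\gamma$, that is the arcs along which the normal to $\de K$ points in all directions. An arc with no turns is a problem in one dimension less, and is handled by induction. The frequency is replaced by the mean width of the remaining part of the path, as seen from its starting point. The use of the mean width as a monotone quantity is borrowed from the work of Manselli and Pucci \cite{MP} on steepest descent curves. A geometric growth of consecutive windings also plays a role in \cite{LP}.

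There are five sections. After the preliminaries, we bound the oscillation of $\gamma'$ in the interior of an arc. We then show that a small drop of the mean width forces $\gamma$ to be almost straight, and deduce the upper bounds by a covering argument. The last section contains the lower bound.

\section{Preliminaries and notation}\label{s:prelim}

The letters $C,C_0,C_1,C_2$ denote absolute constants, and $I,J$ denote compact intervals. A \emph{convex body} is a closed convex set $K\subsetneq\R^d$ with nonempty interior. A \emph{shortest path} is a curve in $\de K$ of least length among the curves in $\de K$ with the same endpoints. We shall use that the nearest point projection onto $K$ is $1$-Lipschitz and maps the complement of the interior of $K$ to $\de K$.

\begin{definition}[Total curvature]
The total curvature $\tc(\gamma)$ of an injective curve is the supremum, over all inscribed polygonal lines, of the sum of their exterior angles.
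\end{definition}

For a polygonal line this is the sum of its own exterior angles, and for a unit speed $C^2$ curve it is $\int|\gamma''|$, see \cite{AR}. By its definition, $\tc$ is lower semicontinuous under pointwise convergence of injective curves to an injective curve. The next result is needed only to pass from smooth bodies to general ones.

\begin{theorem}[Shortest paths do not branch, see \cite{AKP} and {\cite[Chapter 10]{BBI}}]\label{t:branch}
The boundary of a compact convex body in $\R^d$, $d\geq 3$, has nonnegative curvature in the sense of Alexandrov. Consequently, if $\gamma\colon[0,L]\to\de K$ is a unit speed shortest path and $0<s<t<L$, then $\gamma|_{[s,t]}$ is the only shortest path from $\gamma(s)$ to $\gamma(t)$.
\end{theorem}

Until the end of the proof of Proposition~\ref{p:induction} we work in the following setting.

\begin{assumption}\label{a:smooth}
$K$ is a compact convex body with smooth boundary, and $\gamma$ is a unit speed shortest path in $\de K$.
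\end{assumption}

Let $v=\gamma'$ and let $\nu(t)$ be the outer unit normal at $\gamma(t)$. Then
\begin{equation}\label{e:ode}
v'=-\kappa\,\nu\qquad\text{with }\kappa\geq0 .
\end{equation}
For an interval $J$ and for times $s\neq t$ we set
\[
\mu(J):=\int_J\kappa\,,\qquad \theta(J):=\diam v(J)\,,\qquad \bv(s,t):=\frac{\gamma(t)-\gamma(s)}{t-s}\,.
\]
Thus $\mu(J)=\tc(\gamma|_J)$. If $s,t\in J$, then $\bv(s,t)$ lies in the convex hull $V(J)$ of $v(J)$, which has diameter $\theta(J)$. Since $K$ is convex and $\nu\cdot v=0$, we have
\begin{equation}\label{e:convex}
\nu(t)\cdot\big(\gamma(s)-\gamma(t)-(s-t)v(t)\big)\leq0\qquad\text{for all }s,t ,
\end{equation}
or equivalently
\begin{equation}\label{e:convex2}
\nu(t)\cdot\bv(t,s)\leq\nu(t)\cdot v(t)\leq\nu(t)\cdot\bv(r,t)\qquad\text{for all }r<t<s .
\end{equation}

The first lemma holds for every geodesic, and is in the spirit of Liberman's lemma \cite{Lib}.

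\begin{lemma}[Monotonicity]\label{l:mono}
For fixed $s$, the function $t\mapsto|s-t|\,|v(t)-\bv(s,t)|$ is nonincreasing for $t<s$ and nondecreasing for $t>s$. Moreover
\begin{equation}\label{e:max}
|v(t)-\bv(r,s)|\leq|v(r)-\bv(r,s)|+|v(s)-\bv(r,s)|\qquad\text{for }t\in[r,s].
\end{equation}
\end{lemma}

\begin{proof}
The function in question is the norm of $E_s(t):=\gamma(t)+(s-t)v(t)-\gamma(s)$. By \eqref{e:ode} we have $(|E_s|^2)'=-2(s-t)\kappa\,\nu\cdot E_s$, and $\nu\cdot E_s\geq0$ by \eqref{e:convex}. This proves the first claim. For the second, note that $(s-r)(v(t)-\bv(r,s))=E_s(t)-E_r(t)$, while $|E_s(t)|\leq|E_s(r)|$ and $|E_r(t)|\leq|E_r(s)|$.
\end{proof}

The second lemma is the only consequence of minimality that we use.

\begin{lemma}[Comparison]\label{l:tent}
Let $s<t$ satisfy $\nu(s)\cdot\nu(t)\geq-\frac12$. Set $w:=\bv(s,t)$, $a:=\nu(s)\cdot(v(s)-w)$ and $b:=\nu(t)\cdot(w-v(t))$. Then $a,b\geq0$ and
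\begin{equation}\label{e:tent}
\frac1{t-s}\int_s^t|v-w|^2\leq4ab .
\end{equation}
\end{lemma}

\begin{proof}
The signs of $a$ and $b$ follow from \eqref{e:convex2}. Let $u$ be the unit vector in the direction of $\nu(s)+\nu(t)$, so that $c:=u\cdot\nu(s)=u\cdot\nu(t)\geq\frac12$. Put $\alpha:=a/c$, $\beta:=b/c$ and
\[
z(r):=\gamma(s)+(r-s)w+\min\{\alpha(r-s),\beta(t-r)\}\,u\,,\qquad r\in[s,t].
\]
Since $\nu\cdot v=0$, we have $\nu(s)\cdot(w+\alpha u)=0$ and $\nu(t)\cdot(w-\beta u)=0$. Hence $z$ joins $\gamma(s)$ to $\gamma(t)$ within the union of the tangent hyperplanes at these points, and it avoids the interior of $K$. Projecting onto $K$, we see that its length is at least $t-s$. By the Cauchy--Schwarz inequality,
\[
1\leq\frac1{t-s}\int_s^t|z'|^2=|w|^2+\alpha\beta\leq|w|^2+4ab .
\]
As $|v|=1$, the left hand side of \eqref{e:tent} equals $1-|w|^2$.
\end{proof}

\begin{remark}\label{r:inv}
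In Sections \ref{s:interior} and \ref{s:drop} we use only \eqref{e:ode}--\eqref{e:convex2} and the statements of the two lemmas. These are preserved by translations and reversal of time, and by the rescalings $\lambda^{-1}\gamma(\lambda\,\cdot)$. They are also preserved if we subtract an affine function of $t$ from $\gamma$, keeping $\kappa$ and $\nu$. None of these operations affects $\mu$, $\theta$, or the objects in the next definition.
\end{remark}

\begin{definition}[Turns]\label{d:turn}
Let $W\subset\R^d$ be a linear subspace, and let $P^\perp$ be the orthogonal projection onto $W^\perp$. We set
\[
\eta(J)=\eta_W(J):=\int_J|P^\perp v'|=\int_J|P^\perp\nu|\,\kappa\,.
\]
Given $0<\eps\leq\frac14$ and $W\neq\{0\}$, we call $J$ a \emph{turn} if for every unit vector $e\in W$ there is $t\in J$ with $\nu(t)\cdot e\geq\eps$.
\end{definition}

A turn has positive length. The subspace $W$ and the number $\eps$ stay fixed until Section~\ref{s:cover}. One should think of $\eta$ as the part of the curvature which has already been estimated.

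\begin{lemma}\label{l:turn}
Let $J\subset I$ be a turn, let $w$ be the difference of two points of $V(I)$, and let $h\geq0$. If $\nu(t)\cdot w\leq h$ for all $t\in J$, then $|w|\leq\frac2\eps\,(h+\eta(I))$.
\end{lemma}

\begin{proof}
We have $|P^\perp w|\leq\eta(I)$. Let $w':=w-P^\perp w\in W$ and choose $t\in J$ with $\nu(t)\cdot w'\geq\eps|w'|$. Then $\eps|w'|\leq h+\eta(I)$, and the claim follows.
\end{proof}

\section{Interior bounds on the oscillation}\label{s:interior}

We show that two turns control the oscillation of $v$ between them, and that a turn which is short compared with its distance from the endpoints has small oscillation.

\begin{proposition}[Oscillation bounds]\label{p:interior}
There is $C_0\geq1$ such that the following holds for every interval $I$.
\begin{itemize}
\item[(i)] If $J_-,J_+\subset I$ are turns containing respectively the left and the right endpoint of $I$, then
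\[
\theta(I)\leq\frac4\eps\big(\theta(J_-)+\theta(J_+)+2\eta(I)\big).
\]
\item[(ii)] If $J\subset I$ is a turn and $\dist(J,\de I)=R\,|J|>0$, then
\[
\theta(J)\leq\frac{C_0}\eps\Big(\frac{\theta(I)}R+\eta(I)\Big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $I=[r,s]$ and $w:=\bv(r,s)-v(r)$. For $t\in J_-$,
\[
(s-r)w=\big(\gamma(s)-\gamma(t)-(s-t)v(t)\big)+\int_r^t(v-v(r))+(s-t)(v(t)-v(r)).
\]
The last two terms together have norm at most $(s-r)\theta(J_-)$, so \eqref{e:convex} gives $\nu(t)\cdot w\leq\theta(J_-)$. By Lemma~\ref{l:turn},
\[
|v(r)-\bv(r,s)|\leq\tfrac2\eps\big(\theta(J_-)+\eta(I)\big).
\]
Reversing time we get the same bound for $|v(s)-\bv(r,s)|$, with $J_+$ in place of $J_-$. Now apply \eqref{e:max}.

(ii) We may assume $R\geq8$, since otherwise $\theta(J)\leq 8\theta(I)/R$. After translating and rescaling, $J=[0,\ell]$ with $\ell=4/R\leq\frac12$, and $[-4,4]\subset I$. Write $M:=\theta(I)$. For $t\in J$ and $s\in[1,4]$, comparing averages of $v$ over nested intervals gives
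\begin{equation}\label{e:averages}
|\bv(t,s)-\bv(0,s)|\leq M\ell\,,\qquad|\bv(-1,t)-\bv(-1,0)|\leq M\ell\,.
\end{equation}
By \eqref{e:convex2} it follows that $\nu(t)\cdot(\bv(0,s)-\bv(-1,0))\leq2M\ell$ for all $t\in J$. Lemma~\ref{l:turn} then yields
\[
|\bv(0,s)-\bv(-1,0)|\leq\omega:=\tfrac2\eps\big(2M\ell+\eta(I)\big)\qquad\text{for }s\in[1,4].
\]
Subtracting an affine function, we may assume $\gamma(-1)=\gamma(0)=0$. Then $|\gamma(s)|\leq s\omega$ on $[1,4]$, and in particular $|\bv(i,j)|\leq8\omega$ for all integers $0\leq i<j\leq4$.

Among any three unit vectors, two have scalar product at least $-\frac12$. So Lemma~\ref{l:tent} applies to some pair of times $i<j$ in $\{1,2,3\}$. By \eqref{e:convex2}, the corresponding numbers $a,b$ satisfy
\[
a\leq\nu(i)\cdot\big(\bv(0,i)-\bv(i,j)\big)\leq16\omega\,,\qquad b\leq\nu(j)\cdot\big(\bv(i,j)-\bv(j,4)\big)\leq16\omega\,.
\]
Hence there is $t'\in[1,3]$ with $|v(t')-\bv(i,j)|\leq32\omega$, and so $|v(t')|\leq40\omega$. Also $|\bv(-1,t')|\leq\omega$. For $t\in J$, Lemma~\ref{l:mono} with $s=-1$ now gives
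\[
|v(t)-\bv(-1,t)|\leq(1+t')\,|v(t')-\bv(-1,t')|\leq164\,\omega\,.
\]
By \eqref{e:averages}, $|\bv(-1,t)|\leq M\ell\leq\omega$. Therefore $\theta(J)\leq330\,\omega$, which proves the claim.
\end{proof}

\section{Small width drop implies straightness}\label{s:drop}

We now introduce the monotone quantity. When it is almost constant between two scales, the path behaves there like a geodesic on a cone with vertex at its starting point. Such a geodesic quickly becomes radial, and then stops bending.

\begin{definition}[Width function]
Given an interval $I=[0,T]$, for $0<t\leq T$ and $e\in S^{d-1}$ we set
\[
p(t):=\bv(0,t)\,,\qquad h_t(e):=\max_{t\leq s\leq T}p(s)\cdot e\,,\qquad\Phi(t):=\int_{S^{d-1}}h_t(e)\,de\,,
\]
where $de$ is the uniform probability measure.
\end{definition}

Thus $\Phi(t)$ is half the mean width of the convex hull of $p([t,T])$. It is nonincreasing in $t$, and $0\leq\Phi\leq\theta(I)$.

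\begin{proposition}[Width drop]\label{p:drop}
Let $I=[0,T]$, let $M>0$ satisfy $\theta(I)\leq M$, and let $0<\delta\leq1$. If $0<r<s<t\leq T/2$ and
\begin{equation}\label{e:drop}
\Phi(r)-\Phi(2t)\leq M\,(\delta/12)^{d+1},
\end{equation}
then
\[
\theta([s,t])^2\leq4M^2\,\frac{r^2}{s^2}+16\,\delta M\,\mu([r,t]).
\]
\end{proposition}

\begin{proof}
The function $g:=h_r-h_{2t}$ is nonnegative. It does not change if a constant vector is subtracted from $p$, so it is $2M$-Lipschitz. The sphere is covered by at most $(3/\rho)^d$ balls of radius $\rho\leq1$ centered on it, so each such ball has measure at least $(\rho/3)^d$. If $g(e)>\delta M$ for some $e$, then $g>\delta M/2$ on the ball of radius $\delta/4$ around $e$, which contradicts \eqref{e:drop}. Hence $h_r\leq h_{2t}+\delta M$.

Assume $\gamma(0)=0$ and fix $\tau\in[r,t]$. Write $\nu=\nu(\tau)$, $v=v(\tau)$ and $G:=h_r(\nu)-\nu\cdot v$. By \eqref{e:convex2} we have $G\geq\nu\cdot(p(\tau)-v)\geq0$. For $\sigma\in[2t,T]$, inequality \eqref{e:convex} reads
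\[
\nu\cdot(p(\sigma)-v)\leq\frac\tau\sigma\,\nu\cdot(p(\tau)-v)\leq\frac G2\,.
\]
Taking the maximum over $\sigma$ we get $G\leq\delta M+G/2$, so $G\leq 2\delta M$. This means that
\begin{equation}\label{e:cone}
\nu(\tau)\cdot\big(p(\sigma)-v(\tau)\big)\leq2\delta M\qquad\text{for all }\tau\in[r,t],\ \sigma\in[r,T].
\end{equation}

By \eqref{e:ode} and \eqref{e:cone} with $\sigma=\tau$,
\[
\frac d{d\tau}\,|\tau v-\gamma|^2=2\tau^2\kappa\;\nu\cdot(p-v)\leq4\delta M\tau^2\kappa\,.
\]
Integrating over $[r,s]$ and dividing by $s^2$, we obtain
\[
|v(s)-p(s)|^2\leq M^2\,\frac{r^2}{s^2}+4\delta M\,\mu([r,s]).
\]
Using \eqref{e:cone} with $\sigma=s$, we also have $\frac d{d\tau}|v(\tau)-p(s)|^2\leq4\delta M\kappa$ on $[s,t]$. Therefore
\[
|v(\tau)-p(s)|^2\leq M^2\,\frac{r^2}{s^2}+4\delta M\,\mu([r,t])\qquad\text{for all }\tau\in[s,t],
\]
and the proposition follows.
\end{proof}

We call a sequence of intervals \emph{consecutive} if each begins where the previous one ends. The next statement says that along consecutive turns the oscillation has no broad local maximum, unless $\eta$ accounts for it.

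\begin{corollary}\label{c:nomax}
There is $C_1$ with the following property. Let $N\geq\eps^{-C_1d}$, and let $J_{-N},\dots,J_N$ be consecutive turns such that
\begin{equation}\label{e:H}
\mu(J_i)\leq\eps^{-1}\big(\theta(J_i)+\eta(J_i)\big)
\end{equation}
and $\theta(J_i)\leq2\theta(J_0)$ for every $i$. Then $\theta(J_0)\leq\eps^{-C_1}\,\eta(J_{-N}\cup\dots\cup J_N)$.
\end{corollary}

\begin{proof}
Write $\vartheta:=\theta(J_0)$ and $\eta_*:=\eta(J_{-N}\cup\dots\cup J_N)$, and suppose the conclusion fails. Then $\vartheta>0$ and, for $C_1$ large,
\begin{equation}\label{e:smalleta}
\eta_*\leq\frac{\eps^2\vartheta}{32\,C_0}\,.
\end{equation}
If there were $i<0<j$ with $\theta(J_i)$ and $\theta(J_j)$ both less than $\eps\vartheta/16$, Proposition~\ref{p:interior}(i) would give $\vartheta<\vartheta$. So, reversing time if necessary, $\theta(J_i)\geq\eps\vartheta/16$ for $i=1,\dots,N$. Let $I:=J_1\cup\dots\cup J_N=[0,T]$, and set $M:=20\vartheta/\eps$ and $\lambda:=\eps^2/320$. By Proposition~\ref{p:interior}(i) and \eqref{e:H},
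\begin{equation}\label{e:comparable}
\theta(I)\leq M\,,\qquad\theta(J_i)\geq\lambda M\,,\qquad\mu(J_i)\leq M\qquad\text{for }i=1,\dots,N .
\end{equation}
By \eqref{e:smalleta} we have $C_0\eta(I)/\eps\leq\lambda M/2$. Hence Proposition~\ref{p:interior}(ii) gives
\begin{equation}\label{e:whitney}
|J_i|\geq\beta\dist(J_i,\de I)\,,\qquad\text{where }\beta:=\frac{\eps\lambda}{2C_0}\,.
\end{equation}

One of the two halves of $I$ contains $N'\geq(N-1)/2$ of these turns. From here on we use only \eqref{e:comparable} and \eqref{e:whitney}, which are symmetric under time reversal. So we may assume that $J_i=[t_{i-1},t_i]\subset[0,T/2]$ for $1\leq i\leq N'$. Then \eqref{e:whitney} says that $t_i\geq(1+\beta)t_{i-1}$. Choose
\[
q:=\Big\lceil\frac4{\beta\lambda}\Big\rceil\,,\qquad\delta:=\frac{\lambda^2}{32(q+1)}\,,
\]
so that $(1+\beta)^q\geq4/\lambda\geq 2$.

Let $1\leq i\leq N'-2q-1$, and put $r=t_i$, $s=t_{i+q}$ and $t=t_{i+q+1}$. Then $r/s\leq\lambda/4$, $\mu([r,t])\leq(q+1)M$ and $2t\leq t_{i+2q+1}$. If \eqref{e:drop} held, Proposition~\ref{p:drop} would give $\theta(J_{i+q+1})^2\leq\frac34\lambda^2M^2$, contradicting \eqref{e:comparable}. Thus
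\[
\Phi(t_i)-\Phi(t_{i+2q+1})>M\,(\delta/12)^{d+1}.
\]
Since the total drop of $\Phi$ is at most $M$, summing over $i=1,\,1+(2q+1),\dots$ gives
\[
\Big\lfloor\frac{N'-1}{2q+1}\Big\rfloor\leq(12/\delta)^{d+1}.
\]
Because $\eps\leq\frac14$, the numbers $q$ and $12/\delta$ are bounded by absolute powers of $1/\eps$. Hence $N<\eps^{-C_1d}$ if $C_1$ is large enough, a contradiction.
\end{proof}

\section{Covering argument and the proof of the upper bounds}\label{s:cover}

We cover the path by consecutive turns and argue by induction on the dimension of $W$.

\begin{proposition}\label{p:induction}
There is $C_2\geq 1$ with the following property. Let $A_0:=1$ and $A_k:=(4A_{k-1})^{C_2d}$. Under Assumption~\ref{a:smooth}, for every subspace $W$ of dimension $k$ and every interval $I$,
\begin{equation}\label{e:induction}
\mu(I)\leq A_k\big(\theta(I)+\eta_W(I)\big).
\end{equation}
\end{proposition}

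\begin{proof}
For $k=0$ we have $\eta_W=\mu$. Let $k\geq1$, assume the statement for $k-1$, and set $\eps:=1/(4A_{k-1})$. For an interval $J$ define
\[
f(J):=\min_{e\in W,\,|e|=1}\ \max_{t\in J}\ \nu(t)\cdot e\,,
\]
so that $J$ is a turn exactly when $f(J)\geq\eps$. The function $t\mapsto f([s,t])$ is continuous, nondecreasing, and nonpositive at $t=s$. Since $\nu$ is uniformly continuous, the lengths of turns are bounded below. So, starting from the left, we can divide $I$ into consecutive intervals $J_1,\dots,J_{n+1}$, with $n\geq0$, such that $f(J_i)=\eps$ for $i\leq n$ and $f(J_{n+1})\leq\eps$. Write $\theta_i:=\theta(J_i)$.

We first estimate the curvature of each piece. For each $i\leq n+1$ there is a unit vector $e\in W$ with $\nu\cdot e\leq\eps$ on $J_i$. There $|\nu\cdot e|\leq2\eps-\nu\cdot e$, and by \eqref{e:ode}
\[
\int_{J_i}|\nu\cdot e|\,\kappa\leq2\eps\,\mu(J_i)+\int_{J_i}v'\cdot e\leq2\eps\,\mu(J_i)+\theta_i\,.
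\]
We apply the inductive hypothesis to $W':=W\cap e^\perp$. Since $\eta_{W'}(J_i)\leq\eta_W(J_i)+\int_{J_i}|\nu\cdot e|\kappa$, we find
\[
\mu(J_i)\leq A_{k-1}\big(2\theta_i+\eta_W(J_i)\big)+\tfrac12\,\mu(J_i).
\]
Thus \eqref{e:H} holds for every $i\leq n+1$. Summing over $i$,
\begin{equation}\label{e:sum}
\mu(I)\leq\eps^{-1}\Big(\sum_{i=1}^n\theta_i+\theta(I)+\eta_W(I)\Big).
\end{equation}

It remains to bound the sum of the oscillations. Let $N:=\lceil\eps^{-C_1d}\rceil$. Call an index $j\in\{1,\dots,n\}$ \emph{terminal} if $j\leq N$, or $j>n-N$, or
\[
\theta_j\leq\eps^{-C_1}\,\eta_W(J_{j-N}\cup\dots\cup J_{j+N}).
\]
Then
\begin{equation}\label{e:terminal}
\sum_{j\text{ terminal}}\theta_j\leq2N\,\theta(I)+(2N+1)\,\eps^{-C_1}\eta_W(I).
\end{equation}
If $i$ is not terminal, Corollary~\ref{c:nomax} provides an index $i'$ with $|i'-i|\leq N$ and $\theta_{i'}>2\theta_i$. Iterating, from any index $i$ we reach a terminal index $j$ after some number $l\geq0$ of steps, and then $|i-j|\leq lN$ and $\theta_i\leq2^{-l}\theta_j$. Each pair $(j,l)$ arises from at most $2lN+1$ indices $i$. Hence
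\[
\sum_{i=1}^n\theta_i\leq\sum_{l\geq0}(2lN+1)2^{-l}\sum_{j\text{ terminal}}\theta_j=(4N+2)\sum_{j\text{ terminal}}\theta_j\,.
\]
Together with \eqref{e:sum} and \eqref{e:terminal}, this gives $\mu(I)\leq\eps^{-C_2d}(\theta(I)+\eta_W(I))$ for an absolute constant $C_2$, which is \eqref{e:induction}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{t:main}]
We have $\log(4A_k)\leq(C_2d+1)\log(4A_{k-1})$, so $2A_d\leq\exp((Cd)^d)$. For $W=\R^d$ the term $\eta_W$ vanishes, and Proposition~\ref{p:induction} gives \eqref{e:linear}. Since $\theta\leq2$, it also gives $\tc(\gamma)\leq2A_d$ under Assumption~\ref{a:smooth}.

Now let $K$ be any convex body, and let $\gamma\colon[0,L]\to\de K$ be a unit speed shortest path. Intersecting $K$ with the closed ball of radius $2L$ centered at $\gamma(0)$, we may assume that $K$ is compact. We may also assume that $0$ is an interior point of $K$. Choose smooth convex bodies $K_j$ with $K\subset K_j\subset(1+\frac1j)K$, and fix $0<s<t<L$.

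Projecting the arc $(1+\frac1j)\gamma|_{[s,t]}$ onto $K_j$, we obtain a curve in $\de K_j$ of length at most $(1+\frac1j)(t-s)$, whose endpoints converge to $\gamma(s)$ and $\gamma(t)$. Let $\gamma_j\colon[s,t]\to\de K_j$ be a constant speed shortest path with the same endpoints. A subsequence of $(\gamma_j)$ converges uniformly to a $1$-Lipschitz curve in $\de K$ from $\gamma(s)$ to $\gamma(t)$. By Theorem~\ref{t:branch} this curve is $\gamma|_{[s,t]}$, so $\tc(\gamma|_{[s,t]})\leq2A_d$ by lower semicontinuity. Every polygonal line inscribed in $\gamma$ is a limit of lines inscribed in such subarcs. Therefore $\tc(\gamma)\leq2A_d$.
\end{proof}

\section{Long spirals and the proof of the lower bound}

We show that a polygon which always moves towards its own later vertices can be converted into the sequence of directions of a shortest path. The existence of curves of this kind with length exponential in the dimension is, as we recall, an unpublished observation attributed to Nazarov. We claim no novelty for it, and we construct below the one we need.

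\begin{lemma}\label{l:polygon}
Let $0<\rho\leq1$, and let $c_0,\dots,c_{m+1}\in\R^d$ satisfy $|c_i|^2=1+\rho^2$, $|c_{i+1}-c_i|=2\rho$ and
\begin{equation}\label{e:obtuse}
|c_i-c_l|^2>|c_i-c_{l+1}|^2+4\rho^2\qquad\text{whenever }i\geq l+2 .
\end{equation}
Then the boundary of some convex polyhedron contains a shortest path made of $m+1$ segments, whose directions are the unit vectors $v_i:=\frac12(c_i+c_{i+1})$, $i=0,\dots,m$.
\end{lemma}

\begin{proof}
Set $\nu_i:=(c_i-c_{i+1})/(2\rho)$. Then $v_i$ and $\nu_i$ are orthogonal unit vectors, and
\begin{equation}\label{e:centers}
c_i=v_i+\rho\,\nu_i=v_{i-1}-\rho\,\nu_{i-1}\qquad\text{for }1\leq i\leq m .
\end{equation}
We have $\nu_l\cdot c_{l+1}=-\rho$, and \eqref{e:obtuse} says that $\nu_l\cdot c_i<-\rho$ for $i\geq l+2$. We record three consequences.
\begin{itemize}
\item[(a)] For $l<i$ we have $\nu_l\cdot v_i\leq0$, because $v_i=\frac12(c_i+c_{i+1})$.
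\item[(b)] We have $2\rho\,\nu_{i-1}\cdot\nu_i=\nu_{i-1}\cdot(c_i-c_{i+1})>0$. By \eqref{e:centers} it follows that $\nu_i\cdot v_{i-1}=\rho(1+\nu_{i-1}\cdot\nu_i)>\rho$.
\item[(c)] There is $\beta>0$ such that, whenever $l\leq i-2$, the component of $c_i$ orthogonal to $\nu_l$ has norm at most $1-\beta$.
\end{itemize}

Fix $\Lambda\geq1+\frac{10}{\beta\rho}$, where we may assume $\beta\leq1$. Define
\[
P_0:=0\,,\qquad P_{i+1}:=P_i+\Lambda^iv_i\,,\qquad L_i:=\sum_{0\leq k<i}\Lambda^k .
\]
Note that $|P_i|\leq L_i\leq\frac{\beta\rho}{10}\Lambda^i$. Let $\Pi_i$ be the hyperplane $\{\nu_i\cdot(x-P_i)=0\}$, which contains $P_i$ and $P_{i+1}$, and let
\[
K_i:=\{x\in\R^d:\ \nu_l\cdot(x-P_l)\leq0\ \text{ for all }l\leq i\}.
\]
By (a), $\nu_i\cdot(P_j-P_i)\leq0$ for $j\geq i$. By (b),
\begin{equation}\label{e:far}
\nu_i\cdot(P_i-P_j)\geq\rho\Lambda^{i-1}-L_{i-1}\geq\tfrac\rho2\,\Lambda^{i-1}\qquad\text{for }j<i .
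\end{equation}
Hence the polygonal line $P_0P_1\dots P_{m+1}$, of length $L_{m+1}$, lies in $\de K_m$. Moreover $K_m$ coincides with a half-space near $P_0$, so it is a convex body.

We claim that every curve in $\de K_i$ from $0$ to a point $x\in\Pi_i$ has length at least
\[
f_i(x):=L_i+v_i\cdot(x-P_i).
\]
Since $f_m(P_{m+1})=L_{m+1}$, this proves the lemma. The claim is clear for $i=0$, and we proceed by induction. Let $y$ be the first point of the curve on $\Pi_i$. By \eqref{e:far} we have $0\notin\Pi_i$, so the part of the curve up to $y$ lies in $\de K_{i-1}$, and $y\in\Pi_l$ for some $l<i$. As $f_i$ is $1$-Lipschitz, it suffices to show that this part has length at least $f_i(y)$. By \eqref{e:centers},
\[
f_i(y)=L_i+c_i\cdot(y-P_i).
\]

If $l=i-1$, then \eqref{e:centers} also gives $f_i(y)=L_i+v_{i-1}\cdot(y-P_i)=f_{i-1}(y)$, and the inductive hypothesis applies.

If $l\leq i-2$, then $|\nu_l\cdot y|=|\nu_l\cdot P_l|\leq L_{i-1}$. Since $|c_i|\leq2$, property (c) gives $c_i\cdot y\leq(1-\beta)|y|+2L_{i-1}$. Since $c_i\cdot v_{i-1}=1$, we also have $L_i-c_i\cdot P_i=L_{i-1}-c_i\cdot P_{i-1}\leq3L_{i-1}$. Thus
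\[
f_i(y)\leq|y|-\beta|y|+5L_{i-1}.
\]
Finally, \eqref{e:far} gives $|y|\geq\nu_i\cdot y=\nu_i\cdot P_i\geq\frac\rho2\Lambda^{i-1}\geq5L_{i-1}/\beta$. Hence $f_i(y)\leq|y|$, and $|y|$ is a lower bound for the length.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{t:main}]
Let $n:=\lfloor d/2\rfloor$ and $b:=100$, and consider the curve
\[
u(\tau):=\big(2^{k/2}\,b^{-k}\,e^{\mathrm i\,b^k\tau}\big)_{k=0}^{n-1}\in\C^n\subset\R^d .
\]
Its norm is a constant with $1\leq|u|^2<2$, and its speed is the constant $S:=\sqrt{2^n-1}$. Moreover $|u(\tau)-u(\tau')|^2=F(\tau-\tau')$, where
\[
F(0)=0\,,\qquad F'(\tau)=2\tau\sum_{k=0}^{n-1}2^k\,\frac{\sin(b^k\tau)}{b^k\tau}\,.
\]
Given $0<\tau\leq1$, let $j\leq n-1$ be the largest index with $b^j\tau\leq1$. The terms of the sum with $k\leq j$ are positive, and the one with $k=j$ is at least $2^j\sin1$. The term $k=j+1$, if present, is at least $-2^{j+1}/\pi$. Each term with $k\geq j+2$ is at least $-2^kb^{j+1-k}$. So the sum is at least
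\[
2^j\Big(\sin1-\frac2\pi-\frac4{b-2}\Big)>\frac1{10}\,,
\]
and $F'>0$ on $(0,1]$. Also $F'(\tau)/\tau\to2S^2$ as $\tau\to0$. It follows that, for every sufficiently small $h>0$, we have $F'>S^2h$ on $[h,1]$. Since $F(h)\leq S^2h^2$, we conclude that
\begin{equation}\label{e:increments}
F((j+1)h)-F(jh)>F(h)\qquad\text{whenever }j\geq1\text{ and }(j+1)h\leq1 .
\end{equation}

Take $m$ large, $h:=1/(m+1)$, and $c_i:=r_h\,u(ih)$ for $i=0,\dots,m+1$. Here $r_h>0$ is chosen so that the midpoints $v_i=\frac12(c_i+c_{i+1})$, which all have the same norm, are unit vectors. Then $r_h\to1/|u|$ and $\rho:=\frac12r_h\sqrt{F(h)}\to0$ as $m\to\infty$. Condition \eqref{e:obtuse} is \eqref{e:increments} with $j=i-l-1$, so Lemma~\ref{l:polygon} applies and gives
\[
\cT_d\geq\sum_{i=1}^m|v_i-v_{i-1}|=\frac m2\,r_h\sqrt{F(2h)}\,.
\]
Letting $m\to\infty$, we obtain $\cT_d\geq S/|u|\geq2^{\frac n2-1}\geq2^{\frac d4-2}$.
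\end{proof}

\end{document}
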